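\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newproof{pf}{Proof}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}

\begin{document}
\title{Neighbour sum distinguishing total colourings with $\Delta+3$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A proper total colouring of a graph with numbers is \emph{neighbour sum distinguishing} if adjacent vertices get different sums, where the sum at a vertex consists of its own colour and the colours of its edges. Pil\'sniak and Wo\'zniak conjectured that the colours $1,\ldots,\Delta+3$ always suffice. We prove this for all graphs of sufficiently large maximum degree $\Delta$. The bound is attained by complete graphs of odd order, and the best published general bound was $\Delta+O(\sqrt\Delta)$. We also prove a conjecture of Przyby{\l}o that arbitrary lists of $(1+o(1))\Delta$ real numbers suffice. The main construction shuffles a Vizing colouring by random Kempe changes, and then uses the two remaining colours to fix the vertex colours and the sums together.
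\end{abstract}

\maketitle

\section{Introduction}

\subsection{Origins}
All graphs are finite and simple, and $\Delta$ denotes the maximum degree. The idea of telling vertices apart by sums of edge labels goes back to the irregularity strength of Chartrand et al.~\cite{Chartrand}. If only adjacent vertices are to be distinguished, the labels $1,2,3$ suffice in every graph without isolated edges. This was conjectured by Karo\'nski, {\L}uczak and Thomason~\cite{KLT} and proved by Keusch~\cite{Keusch}.

When the labelling must be a proper edge colouring, at least $\Delta$ labels are needed, and one asks how many more. For distinguishing neighbours by \emph{sets} of colours, Hatami~\cite{Hatami} showed that $\Delta+300$ colours suffice for large $\Delta$, and Joret and Lochet~\cite{JL} lowered this to $\Delta+19$. The version with sums, introduced by Flandrin et al.~\cite{Flandrin}, is harder. With $\Delta+C$ colours a vertex of degree $\Delta$ has about $\Delta^C$ possible sets, but only about $C\Delta$ possible sums.

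\subsection{Total Colouring Conjecture}
A \emph{proper total colouring} assigns colours to the vertices and edges so that adjacent or incident elements get different colours. The least number of colours needed is $\chi''(G)$. The Total Colouring Conjecture of Behzad~\cite{Behzad} and Vizing~\cite{Vizing} asserts that $\chi''(G)\le\Delta+2$. Molloy and Reed~\cite{MRtotal} proved that $\chi''(G)\le\Delta+10^{26}$ for large $\Delta$. Coker and Johannson~\cite{CJ} showed that a bounded number of further colours allows one to distinguish neighbours by sets as well.

\subsection{Main Objective and Tools}
The \emph{weighted degree} $s(v)$ of a vertex in a total colouring is its colour plus the sum of the colours of its edges. Let $\chi''_{\Sigma}(G)$ be the least $k$ for which some proper total colouring with colours from $[k]=\{1,\ldots,k\}$ has $s(u)\ne s(v)$ for every edge $uv$.

\begin{conjecture}[Pil\'sniak and Wo\'zniak~\cite{PW}]\label{conj}
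Every graph satisfies $\chi''_{\Sigma}(G)\le\Delta+3$.
\end{conjecture}

Complete graphs of odd order at least three need $\Delta+3$ colours~\cite{PW}. Przyby{\l}o~\cite{P1} proved the conjecture asymptotically, with error term $O(\Delta^{5/6}\ln^{1/6}\Delta)$. Loeb, Przyby{\l}o and Tang~\cite{LPT} reduced this to $O(\Delta^{2/3}\ln^{1/3}\Delta)$, and Przyby{\l}o~\cite{P2} to $O(\sqrt\Delta)$. The paper~\cite{P1} ends with two further conjectures: that $\Delta+C$ colours suffice for an absolute constant $C$, and that lists of $(1+o(1))\Delta$ real numbers suffice.

We prove Conjecture~\ref{conj} for all sufficiently large $\Delta$ (Theorem~\ref{main}), and both of the latter conjectures in full (Corollary~\ref{cor} and Theorem~\ref{list}).

Throughout, $\Delta$ is large. An event is \emph{negligible} if its probability is $\Delta^{-\omega(1)}$. Besides the theorems of Vizing and Hall and the inequalities of Chernoff, Hoeffding and McDiarmid, we use the following results.

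\begin{theorem}[Local Lemma, see~\cite{MRbook}]\label{LLL}
Consider finitely many events determined by independent random variables. Write $A\sim B$ if $A\ne B$ and the two events depend on a common variable. If there are numbers $x_A\in[0,1)$ with $\Prob(A)\le x_A\prod_{B\sim A}(1-x_B)$ for all $A$, then with positive probability no event occurs.
\end{theorem}

Call a family of events \emph{local} if each shares variables with $\Delta^{O(1)}$ others. All members of a local family of negligible events can thus be avoided at once.

\begin{theorem}[Haxell~\cite{Haxell}]\label{Hax}
If the vertices of a graph of maximum degree at most $D$, where $D\ge1$, are partitioned into parts of size at least $2D$, then some independent set meets every part.
\end{theorem}

\begin{theorem}\label{conc}
Let $Y$ be a function of finitely many independent random variables.
\begin{itemize}
\item[(i)] Suppose that $Y$ is a sum of terms with values in $[0,1]$, and each variable influences at most four terms. Then $\Prob(|Y-\Ex Y|\ge t)\le2\exp(-t^2/(8(\Ex Y+t)))$.
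\item[(ii)] Let $Y_i$ be the value of $Y$ after resampling the $i$th variable, and let $V=\sum_i\Ex'(Y-Y_i)^2$, where $\Ex'$ averages over the resampling only. Then $\Ex|Y-\Ex Y|^q\le(Cq)^{q/2}\,\Ex V^{q/2}$ for all $q\ge2$, with an absolute constant $C$.
\end{itemize}
\end{theorem}

Part (i) is Chernoff's argument combined with Finner's inequality~\cite{Finner}. Part (ii) is due to Boucheron, Bousquet, Lugosi and Massart~\cite{BBLM}. We use it, via Markov's inequality, as follows. If $V\le\Delta^{O(1)}$ always, and $V\le v$ outside a negligible event, where $v\ge1/\Delta$, then $|Y-\Ex Y|\le\Delta^{0.01}\sqrt v$ outside a negligible event.

A \emph{layer} on a set is a random permutation that transposes each of some fixed disjoint pairs independently with probability $1/2$.

\begin{theorem}[Morris~\cite{Morris}]\label{Thorp}
On a set of size $n$ there are $O(\ln^5n)$ independent layers whose product is within total variation distance $O(1/n)$ of a uniformly random permutation.
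\end{theorem}

For even $n$ this follows from Morris's bound $O(\ln^4n)$ on the mixing time of the Thorp shuffle, each step of which is a layer followed by a fixed permutation. For odd $n$, shuffle all elements but $a$, and then all but $b\ne a$. Two uniform shuffles of this kind give the uniform distribution on the permutations not sending $a$ to $b$.

\begin{theorem}[Keevash~\cite{K1,K2}]\label{Kee}
There are $\eps_0>0$ and $n_0$ with the following property. Let $H$ be a graph on $n\ge n_0$ vertices with minimum degree at least $(1-\eps_0)n$, and let $|k-n|\le\eps_0n$. Let each vertex $v$ have a set of exactly $d_H(v)$ colours from $[k]$. Suppose that each colour lies in an even number, at least $(1-\eps_0)n$, of these sets. Then $H$ has a proper edge colouring in which every vertex sees exactly its prescribed colours.
\end{theorem}

This is a special case of~\cite[Theorem~3.2]{K2}, itself a case of~\cite[Theorem~7.8]{K1}. Add the colours to $H$ as new vertices and join each $v$ to its colours. We need a decomposition into triangles with two vertices in $H$ and one colour. The divisibility conditions for this are $d_H(v)$ colours at each $v$ and an even degree at each colour. Typicality holds because both $H$ and the added bipartite graph are almost complete.

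\section{General Proof Idea}

Colour the edges with $3,\ldots,\Delta+3$ by Vizing's theorem. Every vertex $x$ then misses the colours $1$ and $2$, and some further colour $m(x)$. Recolouring an edge $ux$ with $1$ or $2$ releases its old colour for use on $u$, as in~\cite{McR}. It also changes the sum at $x$ by an amount that depends on the edge. We would therefore like each vertex to have one outgoing recoloured edge, fixing its colour, and one incoming recoloured edge, fixing its sum. Giving all edges equal weight is a fractional solution to this problem, but one with no room to spare.

We first shuffle the edge colouring by Kempe changes, so that the sums and missing colours around each vertex look random. Long Kempe chains are cut with an extra colour, a device also used by Su and Vu~\cite{SV}. Scattering the sums before adjusting them follows the plan of~\cite{P1}.

Next we round the fractional solution by a semi-random procedure with equalizing coin flips, in the tradition of~\cite{Kahn,MRbook,RS}. Where neighbourhoods are sparse, the first round repeats colours and sums in them. This gain lets us keep a few residue classes of colours and sums in reserve. We also set aside a few vertices that need only one recoloured edge, which is possible because some of them can take the colour $m(x)$. Their spare capacity repairs all the defects left by the rounding.

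Almost complete subgraphs, separated off as in Reed's decomposition~\cite{Reed}, give no such gain. We treat them last. There we choose the vertex colours by Hall's theorem, prescribe the missing colours explicitly, and colour the inner edges by Theorem~\ref{Kee}.

\section{Main Probabilistic Lemmas}

\subsection{Shuffling an Edge Colouring}
Let $G'$ be a spanning subgraph of $G$, let $Q$ be a set of $\Delta+1$ colours, and put $R=\lfloor\ln^6\Delta\rfloor$. A \emph{marked colouring} is a proper edge colouring $\varphi$ with colours from $Q$, together with a \emph{mark} $m(x)\in Q\setminus P(x)$ for each vertex $x$. Here $P(x)$ is the set of colours on the edges at $x$.

A \emph{test} is a sum $\sum_{x\in T}g_x$, with $0\le g_x\le1$, of one of two kinds:
\begin{itemize}
\item $T\subseteq N_{G'}(u)$ for some $u$, and $g_x$ is a function of $P(x)$, $m(x)$ and $\varphi(ux)$;
\item $T$ has at most $2\Delta$ vertices, with pairwise distances at most $2$ in $G$, and $g_x$ is a function of $P(x)$ and $m(x)$.
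\end{itemize}
Its \emph{ideal value} is the sum of the expectations of the $g_x$ when the edges at $x$ and the mark get distinct uniformly random colours.

\begin{lemma}\label{shuffle}
Suppose that each vertex is involved in $\Delta^{O(1)}$ tests. Then there are $X\subseteq E(G')$ and a marked colouring of $G'-X$ such that:
\begin{itemize}
\item[(I)] $X$ is an induced matching of $G$, and covers at most $2R$ vertices in each ball of radius $3$ in $G$;
\item[(II)] for each test, with ideal value $Y^*$, the sum $Y$ of its terms at vertices not covered by $X$ satisfies $|\sqrt Y-\sqrt{Y^*}|\le\Delta^{0.002}$.
\end{itemize}
\end{lemma}

\begin{pf}
Take a Vizing colouring of $G'$. Attach to each vertex a pendant edge with a missing colour, which represents the mark. Fix $R$ layers on $Q$ as in Theorem~\ref{Thorp}, adding trivial ones if necessary, and process them in turn. For each pair of colours in the current layer, the edges with these colours form paths and cycles, which we call \emph{chains}.

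\emph{Cutting.} Put $L=\Delta^{11R}$. Divide each chain with more than $L$ edges into segments of between $L$ and $2L$ edges. We move one non-pendant edge of each segment to $X$. The edges moved for this layer are to be at distance more than $10R$ from one another in $G$, and at distance at least $2$ from those moved earlier.

To see that this is possible, call the set of vertices within distance $1$ of a previously moved edge a zone. A zone has at most $2\Delta$ vertices and diameter at most $3$. A run of consecutive edges of a chain, each meeting a zone, meets fewer than $R$ zones. Otherwise two edges moved for the same layer would be within distance $5R$. Such a run therefore has fewer than $4RΔ$ edges. So each segment has at least $L/(6R\Delta)\ge2\Delta^{10R+3}$ non-pendant edges meeting no zone, and Theorem~\ref{Hax} provides the choice. This gives (I), and all chains now have at most $4L$ edges.

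\emph{Switching.} Interchange the two colours on each chain independently with probability $1/2$. The chains through one vertex belong to different pairs, so the colours at that vertex are permuted by a copy of the current layer.

Fix a test. At any moment, let $Y$ be the sum, over the $x\in T$ not covered by $X$, of the expectation of $g_x$ when the present colours at $x$ are permuted by all remaining layers. Initially $Y=Y^*+O(1)$, and at the end $Y$ is the sum in (II). Cutting changes $Y$ by at most $2$, and switching preserves its expectation.

After switching, the term of $x$ depends only on the chains ending at $x$ or at its pendant neighbour, and on the chain containing $ux$. Hence each chain influences at most four terms. Put $\xi=\Delta^{0.001}$. By Theorem~\ref{conc}(i), $Y$ changes by more than $\xi\sqrt Y+\xi^2$ with probability at most $2e^{-\xi^2/8}$. Each such event shares chains with $\Delta^{O(R)}$ others, so we can avoid them all. Then switching changes $\sqrt Y$ by at most $2\xi$. Summing over the layers gives (II).\qed
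\end{pf}

\subsection{Rounding a Fractional Solution}
Consider a finite set of \emph{resources} with a symmetric and reflexive relation called \emph{clashing}. Its connected components are \emph{channels}, and some one-element channels are declared to be \emph{slots}. An \emph{option} is a set $o$ of two to five resources from distinct channels, with a weight $w(o)\ge0$. An option clashes with whatever one of its members clashes with. We assume that each resource clashes with $\Delta^{O(1)}$ resources and lies in $\Delta^{O(1)}$ options.

We need three quantities.
\begin{itemize}
\item The \emph{load} $\ell(r)$ is the total weight of the options clashing with $r$.
\item The \emph{codegree} of $r,r'$ is the total weight of the options having one member that clashes with $r$ and another that clashes with $r'$.
\item $\pi(r)$ is the sum of $w(o)w(o')$ over the unordered pairs of options that both clash with $r$, but not with each other.
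\end{itemize}
Put $\theta=10^{-3}$.

\begin{lemma}\label{round}
Let $0\le\tau\le\theta^2$. Suppose that all codegrees are at most $\Delta^{-0.8}$, all slots have load at most $1$, and every other resource satisfies
\begin{equation}\label{hyp}
\ell(r)\le1+\tau,\qquad \theta\ell(r)-\tfrac12\theta^2\pi(r)\le\theta-\tau .
\end{equation}
Let $\mathcal T$ be a family of multisets of slots of load at least $1-\beta$. Suppose that each multiset has size at most $3\Delta$ and multiplicities at most $\Delta^{0.01}$, and that each slot lies in $\Delta^{O(1)}$ of them. Then some set of pairwise non-clashing options covers all but $O((\beta+\Delta^{-0.02})\Delta)$ members of each multiset in $\mathcal T$.
\end{lemma}

\begin{pf}
We perform $J$ rounds, where $J$ is least with $(1-\theta)^J\le\Delta^{-0.02}$. Each round selects some options and passes a smaller system to the next. The codegrees will stay below $\mu=\Delta^{-0.7}$, and after the first round (\ref{hyp}) will hold with $\tau=0$.

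\emph{One round.} Activate each option $o$ independently with probability $2\theta w(o)$. All loads are at most $2$, so with probability at least $1-20\theta$ no other active option clashes with $o$. \emph{Select} $o$ if it is active, no other active option clashes with it, and its own independent coin succeeds. The success probability, which is at least $1/2$, is chosen so that $o$ is selected with probability exactly $\theta w(o)$. If $o,o'$ do not clash and $r$ is any resource, then
\begin{equation}\label{pair}
\Prob\left(\begin{array}{c}o\text{ and }o'\text{ are selected, and no}\\ \text{third active option clashes with }r\end{array}\right)\ge(1-44\theta)\,\theta^2w(o)w(o').
\end{equation}

Say that $r$ is \emph{hit} if a selected option clashes with it. For the pairs counted by $\pi(r)$ the events in (\ref{pair}) are disjoint, and each hits $r$ twice. Hence $\Prob(r\text{ is hit})\le\theta\ell(r)-\frac12\theta^2\pi(r)$.

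Put $q(r)=1-\theta$ for slots and $q(r)=(1-\theta)(1+\tau)$ for other resources. By the hypotheses, $q(r)\le1-\Prob(r\text{ is hit})$. Let $r$ \emph{survive} if it is not hit and its own coin succeeds, the coin being chosen so that $r$ survives with probability exactly $q(r)$. The options all of whose members survive are passed on, with weights
$$w'(o)=\frac{(1-\theta)\,w(o)}{\prod_{r\in o}q(r)}.$$
They clash with no selected option. Weights grow by a factor of at most $(1-\theta)^{-4}$ per round, hence by $O(\Delta^{0.08})$ in all. This justifies the bound $\mu$.

\emph{Near independence.} We claim that at most five resources $r_i$ from distinct channels all survive with probability $\prod q(r_i)+O(\mu)$.

To decide whether $r_i$ is hit, query the options clashing with it, and then the options clashing with the active ones found. A query reveals the activation and the coin of an option. Run these explorations in independent copies of the experiment. Let the true experiment take the variables of each option from the first copy that queries it. Its outcomes agree with those of the copies unless some option is queried in two copies and is active in one of them.

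In that case some $r_i$ and $r_j$, with $i\ne j$, are joined by a sequence of at most three distinct options, each active in some copy, in which consecutive terms clash. As $r_i$ and $r_j$ lie in different channels, one of these options clashes with its predecessor and its successor through different members. Sum over the sequences from both ends towards this option. It contributes a factor $O(\mu)$ by the codegree bound, and each other option contributes $O(1)$ by the load bound. This proves the claim.

\emph{Concentration.} Put $D=\ln^2\Delta$. Outside a negligible event, none of the $\Delta^{O(1)}$ resources relevant to a given local statistic clashes with more than $D$ active options. Two facts then hold.
\begin{itemize}
\item[(a)] Resampling one variable changes either the coin of one resource or the selection of $O(D)$ relevant options.
\item[(b)] Fix $r$. For each variable, consider the probability that resampling it changes the coin of $r$ or the set of selected options clashing with $r$. These probabilities have sum $O(D^2)$.
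\end{itemize}
For (b), an option matters only if it clashes with $r$ or with an active option that does. Of such options $O(D^2)$ are active, and the others have total activation probability $O(D)$. Now suppose that each term of a sum depends only on the data in (b) for boundedly many resources. Then the quantity $V$ of Theorem~\ref{conc}(ii) is at most the largest change caused by one variable, times $O(D^2)$ times the total weight of the terms.

For an option $o$ clashing with $r$, let $r_o$ be its member in the channel of $r$. Put
$$Y_r=\sum_{o\text{ clashing with }r}w(o)\prod_{r'\in o\setminus\{r_o\}}\frac{\mathbf 1[r'\text{ survives}]}{q(r')}.$$
By near independence, $\Ex Y_r=\ell(r)+O(\mu)$. By (a) and the codegree bound, one variable changes $Y_r$ by $O(D\mu)$, so $V=O(D^3\mu)$. Thus $|Y_r-\ell(r)|\le\Delta^{-1/4}$ outside a negligible event. The new load of a surviving resource is $Y_r$ if it is a slot, and at most $Y_r/(1+\tau)$ otherwise. After dividing all weights by $1+\Delta^{-1/4}$, every load is at most $1$, and the load of a slot has fallen by at most $2\Delta^{-1/4}$.

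Let $T$ be the part of a multiset in $\mathcal T$ that is present at the start of the round. In the same way, outside a negligible event at most $(1-\theta)|T|+\Delta^{0.6}$ of its members survive. A slot $r$ is hit with probability exactly $\theta\ell(r)$, and is then covered. So its coin fails with probability at most $2\theta(1-\ell(r))$. By Hoeffding's inequality, outside a negligible event at most $2\theta(\beta+2J\Delta^{-1/4})|T|+\Delta^{0.6}$ members of $T$ have a failed coin.

All these negligible events form a local family, and we avoid them. A slot that is never covered either survives all rounds or has a failed coin in some round. Summing the bounds over the rounds completes the proof.\qed
\end{pf}

Note that in the first round we may also avoid any further negligible events, provided that the family remains local.

\section{Main Results}

\begin{theorem}\label{main}
There is $\Delta_0$ such that every graph $G$ of maximum degree $\Delta\ge\Delta_0$ satisfies $\chi''_{\Sigma}(G)\le\Delta+3$.
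\end{theorem}

Colouring first the edges and then the vertices greedily shows that $\chi''_{\Sigma}(G)\le3\Delta+1$ for every graph. Hence we obtain the following.

\begin{corollary}\label{cor}
There is a constant $C$ such that $\chi''_{\Sigma}(G)\le\Delta+C$ for every graph $G$.
\end{corollary}

\begin{theorem}\label{list}
Let $0<\delta<1$, and let $G$ have maximum degree $\Delta\ge\Delta_0(\delta)$. If every vertex and edge has a list of at least $(1+\delta)\Delta$ real numbers, then $G$ has a neighbour sum distinguishing proper total colouring from these lists.
\end{theorem}

\section{Proof of the Main Result}

Fix a sufficiently small $\eps>0$. Put $\tau=\theta^2\eps^6/200$, and fix an integer $p$ that is large in terms of $\tau$. Put
$$k=\Delta+3,\quad Q=\{3,\ldots,k\},\quad N=p^2(p+1),\quad \eta=\Delta^{-0.01},\quad M=\Delta^{0.005}.$$
Implied constants may depend on $\eps$ and $p$, except in Section~\ref{inside}.

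\subsection{Near-Cliques}
Call $v$ \emph{sparse} if $N(v)$ spans at most $(1-\eps^3)\Delta^2/2$ edges.

\begin{lemma}\label{dec}
There are disjoint vertex sets, called near-cliques, that together contain all non-sparse vertices, and such that for each near-clique $K$:
\begin{itemize}
\item[(a)] $(1-2\eps^2)\Delta\le|K|\le(1+2\eps^3)\Delta$, and at most $2\eps^2\Delta^2$ edges leave $K$;
\item[(b)] each vertex of $K$ has at least $(1-2\eps)\Delta$ neighbours in $K$;
\item[(c)] each vertex outside $K$ has at least $\eps\Delta/2$ non-neighbours in $K$.
\end{itemize}
\end{lemma}

\begin{pf}
Let $v$ be non-sparse. Then $d(v)>(1-\eps^3)\Delta$ and $\sum_{z\in N(v)}(\Delta-|N(z)\cap N(v)|)\le\eps^3\Delta^2$. In particular, at most $\eps^3\Delta^2$ edges leave $N(v)$, and at most $\eps^3\Delta^2/2$ are missing inside it. Let $K(v)$ be the set of vertices with at least $(1-\eps)\Delta$ neighbours in $N(v)$. Then $|N(v)\setminus K(v)|\le\eps^2\Delta$ and $|K(v)\setminus N(v)|\le2\eps^3\Delta$, which gives (a)--(c).

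Take a maximal family of non-sparse vertices $v_i$ whose neighbourhoods pairwise share at most $\Delta/2$ vertices. The sets $K(v_i)$ are disjoint. For any non-sparse $u$, some $I=N(u)\cap N(v_i)$ has more than $\Delta/2$ vertices. Each pair between $I$ and $N(u)\setminus I$ is a non-edge in $N(u)$ or an edge leaving $N(v_i)$. Hence $|N(u)\setminus I|\le3\eps^3\Delta$, and $u\in K(v_i)$.\qed
\end{pf}

Vertices in near-cliques are \emph{dense}. For a dense vertex $v$, its neighbours outside its near-clique are \emph{external}, and $e(v)\le2\eps\Delta$ is their number. Vertices of degree at most $\Delta/3$ are \emph{small}. All remaining vertices are \emph{core} vertices; they are sparse.

In each near-clique $K$ choose as many disjoint non-adjacent pairs as possible, but at most $\lfloor\eps\Delta/8\rfloor$. Call $K$ \emph{tight} if this limit is not reached. The unpaired vertices are \emph{singles}. The pairs and the singles are the \emph{units} of $K$, and each unit will get one colour. In a tight near-clique the singles are pairwise adjacent.

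\subsection{Preliminary Edge Colouring}
Let $G'$ arise from $G$ by deleting the edges inside near-cliques. We apply Lemma~\ref{shuffle} to $G'$, and call the ends of the edges of $X$ \emph{exceptional}. Put $S(x)=\sum_{c\in P(x)}c$ for core vertices. For other vertices put $S(x)=m(x)$, which is only a bookkeeping device.

The \emph{state} of $x$ is the pair $(m(x),S(x))$ modulo $N$. The \emph{class} $(t,j)$ at $u$ consists of the non-exceptional $x\in N_{G'}(u)$ with state $t$ and $\varphi(ux)\equiv j\pmod N$. Let $n(u,t,j)$ be its size. We can ensure the following for every vertex $u$ and near-clique $K$.

\begin{itemize}
\item[(K1)] Each of $m(x)$, $S(x)$ and $S(x)-\varphi(ux)$ takes any given value for at most $M$ non-exceptional core neighbours $x$ of $u$.
\item[(K2)] $n(u,t,j)=n(u,t,j')+O(\Delta^{0.6})$ for all $t,j,j'$. Moreover, each of the $N$ values of $(m(x)\bmod(p+1),\ S(x)\bmod p^2)$ is taken by $d_{G'}(u)/N+O(\Delta^{0.6})$ non-exceptional vertices $x\in N_{G'}(u)$.
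\item[(K3)] Each colour lies in $P(x)$ for at most $b_K=M+2\sum_ve(v)/\Delta$ singles $x$ of $K$, where the sum is over the singles $v$ of $K$. In particular $b_K\le5\eps^2\Delta$.
\end{itemize}

It suffices to compute the ideal values, and for (K3) this is immediate. For a core vertex $x$, the number $S(x)$ is a constant minus the sum of the colours of $Q$ missing at $x$. Given $\varphi(ux)$ and the unmarked missing colours, $m(x)$ is uniform on more than $\Delta/3$ values. So the ideal values in (K1) are $O(1)$.

For (K2), suppose first that $x$ is a core vertex missing at least two colours of $Q$. Condition on all its missing colours except $m(x)$ and one other. The colours that remain form a random set of size more than $\Delta/3$. Outside a negligible event it is equidistributed modulo $N$ up to $O(\Delta^{0.6})$. Thus $(\varphi(ux),m(x),S(x))$ is uniform modulo $N$ up to $O(\Delta^{-0.4})$. For any other vertex $x$, the pair $(\varphi(ux),m(x))$ is uniform modulo $N$ up to $O(1/\Delta)$, and $S(x)$ is a constant plus or minus $m(x)$. Since $p+1$ and $p^2$ are coprime, (K2) follows.

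Give the edges of $X$ colour $1$, and colour the exceptional core vertices now. If an edge of $X$ has a core end, give one such end colour $2$. If the other end is also a core vertex, it misses at least two colours of $Q$. Give it one for which the two weighted degrees differ. The edges at exceptional vertices that are already coloured will not change, and we delete these vertices from $G'$. The sets $P(x)$ and numbers $S(x)$ keep their meaning.

\subsection{Options for Colours and Sums}
Put $\rho(x)=2\eps$ for dense vertices, $\rho(x)=d(x)/\Delta$ for core vertices with $d(x)\le\Delta-\Delta^{0.9}$, and $\rho(x)=1$ otherwise. Then
$$\lambda(x):=d_{G'}(x)/(\rho(x)\Delta)\le1,$$
and $\lambda(x)=1-O(\Delta^{-0.1})$ for core vertices. Independently for each vertex $x$ of $G'$, choose a uniformly random \emph{side} $i(x)\in\{1,2\}$, and declare $x$ \emph{mobile} with probability $\rho(x)$.

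A mobile vertex $x$ may get one \emph{outgoing} edge, recoloured $i(x)$, and one \emph{incoming} edge, recoloured $3-i(x)$. This keeps the edge colouring proper. An \emph{arc} $(u,x)$ is an edge of $G'$ between mobile vertices on opposite sides, regarded as outgoing at its tail $u$ and incoming at its head $x$. Put $\omega(ux)=2/(\Delta\rho(u)\rho(x))$.

A core vertex $x$ will be finished in one of four ways. In the table, $c_{\rm out}$ and $c_{\rm in}$ are the old colours of its recoloured edges.
\begin{center}
\begin{tabular}{lll}
recoloured edges & colour of $x$ & weighted degree of $x$\\\hline
both & $c_{\rm out}$ & $S(x)+3-c_{\rm in}$\\
outgoing only & $c_{\rm out}$ & $S(x)+i(x)$\\
incoming only & $m(x)$ & $S(x)+m(x)+3-i(x)-c_{\rm in}$\\
none & any $c\in Q\setminus P(x)$ & $S(x)+c$
\end{tabular}
\end{center}

Let $A=\{1,\ldots,p\}\cup\{1+jp:0\le j<p\}\subseteq\mathbb Z_{p^2}$. Then $A-A=\mathbb Z_{p^2}$, and $0,-1\notin A$. A colour is \emph{reserved} if it is $0$ or $1$ modulo $p+1$. A sum is \emph{reserved} if it lies in $A\cup\{0,-1\}$ modulo $p^2$. Put
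$$\alpha=\Big(1-\frac2{p+1}\Big)\Big(1-\frac{2p+1}{p^2}\Big),\qquad\gamma=\alpha(1+\eta^{1.05}).$$
We take $p$ so large that $1/\alpha\le1+\tau/2$. For any integer $a$, exactly $\alpha N$ residues $c$ modulo $N$ make both the colour $c$ and the sum $a-c$ unreserved. The same holds for $a+c$.

The resources are as follows.
\begin{itemize}
\item There are slots $\mathrm{out}(x)$ and $\mathrm{in}(x)$ for each mobile vertex, and a slot $\mathrm{out}(x)$ for each immobile core vertex. Each edge and each unit also has a slot.
\item The resource $[x,c]$ stands for giving colour $c$ to the core vertex or unit $x$.
\item The resource $\langle x,\sigma\rangle$ stands for giving weighted degree $\sigma$ to the core vertex $x$.
\end{itemize}
Two resources of the second kind clash if they have the same colour and their owners are equal or joined by an edge of $G$. Clashes of the third kind are defined likewise.

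There are three kinds of options.
\begin{itemize}
\item[(O1)] Take an arc $(u,x)$ such that $c=\varphi(ux)$ and $\sigma=S(x)+3-c$ are unreserved. The option consists of $\mathrm{out}(u)$, $\mathrm{in}(x)$ and the slot of $ux$, together with $[u,c]$ if $u$ is a core vertex and $\langle x,\sigma\rangle$ if $x$ is one. Its weight is $\omega(ux)/(\gamma(1-2\eta/N^2))$.
\item[(O2)] Take an immobile core vertex $x$ and $c\in Q\setminus P(x)$ such that $c$ and $S(x)+c$ are unreserved. The option is $\{\mathrm{out}(x),[x,c],\langle x,S(x)+c\rangle\}$. Its weight is $1/(\gamma(1-\rho(x))\Delta)$.
\item[(O3)] Take a unit $U$ and an unreserved $c\in Q$ lying in $P(x)$ for no $x\in U$. The option consists of the slot of $U$ and $[U,c]$. Its weight is $1/(2\Delta)$.
\end{itemize}

Every option has weight $O(\Delta^{-0.9})$. We check that each codegree counts $O(M)$ options. A slot together with another slot, or with a colour, determines at most two options. So does a slot together with a sum, unless the slot is $\mathrm{out}(u)$ for a mobile $u$. In that case the value of $S(x)-\varphi(ux)$ is prescribed, and (K1) applies. Finally, $[w,c]$ and $\langle y,\sigma\rangle$ leave two possible values of $S(x)$ for $x\in N[y]$, and (K1) applies again. So all codegrees are at most $\Delta^{-0.89}$.

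Fix a colour $c$ or a sum $\sigma$. For a set $B$ of core vertices, let $y(B)$ be the total weight of the options containing $[x,c]$, respectively $\langle x,\sigma\rangle$, for some $x\in B$. For a core vertex $v$, let $B_v$ consist of $v$ and of its neighbours $u$ with $|N(u)\cap N(v)|>(1-\eps^3/2)\Delta$. Since $v$ is sparse, $|B_v|\le(1-\eps^3/2)\Delta+1$. We choose the sides and the mobile vertices so that the following hold.

\begin{itemize}
\item[(L1)] For each class $(t,j)$ at each vertex $u$ and each side, the sum of $2/\rho(x)$ over the mobile members $x$ on that side is $n(u,t,j)+O(\Delta^{0.6})$.
\item[(L2)] Each near-clique has at most $3\eps\Delta$ mobile vertices.
\item[(L3)] $y(B)\le|B|/\Delta+0.9\tau$ for every $c$ and $\sigma$, whenever $B$ is the set of core vertices in $N[v]$, in $B_v$ or in $N[v]\cap N[u]$, for a core vertex $v$ and $u\in N(v)$. The same holds if $B$ is the set of core neighbours of a unit.
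\end{itemize}

The failures of these properties form a local family. For (L1) and (L2) they are negligible by Hoeffding's inequality. For (L3), note that at most one potential option contains a given $[x,c]$. The same is true of $\langle x,\sigma\rangle$, because (O1) needs $\sigma\le S(x)$ and (O2) needs $\sigma>S(x)$. The expected weight of this option is at most $(1+o(1))/(\alpha\Delta)$. By (K1), the random choices at one vertex change $y(B)$ by $O(\Delta^{-0.9})$, and these bounds have sum $O(\Delta^{0.1})$. So McDiarmid's inequality applies.

From now on, we discard everything that clashes with the colour or the weighted degree of an exceptional core vertex. By Lemma~\ref{shuffle}(I) and the codegree bound, this lowers the load of a slot by $O(R\Delta^{-0.89})$.

\subsection{Setting Aside a Reserve}
A mobile vertex $u$ is a \emph{possible tail} if $S(u)+i(u)\equiv0\pmod{p^2}$. A mobile vertex $x$ is a \emph{possible head} if $m(x)\equiv0\pmod{p+1}$. A \emph{reserve arc} is an arc $(u,x)$ from a possible tail to a possible head whose colour $c$ satisfies
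$$c\equiv0\pmod{p+1},\qquad S(x)+m(x)+i(u)-c\equiv-1\pmod{p^2}.$$
Recolouring it finishes $u$ and $x$, if they are core vertices, by the second and third rows of the table. The arc claims the corresponding colour and sum resources. The two colours differ because $m(x)\notin P(x)$, and the two sums differ modulo $p^2$.

Given the state and side of $x$, exactly one residue of $c$ modulo $N$ qualifies. Put $a_1=1/((p+1)N)$ and $a_2=1/(p^2N)$. By (K2) and (L1), the reserve arcs leaving a possible tail $u$ have total $\omega$-weight $\lambda(u)a_1+O(\Delta^{-0.4})$. Those entering a possible head $x$ have total weight $\lambda(x)a_2+O(\Delta^{-0.4})$. At a non-core vertex we make up any shortfall from $a_1$ or $a_2$ by a \emph{loop} of the missing weight. A loop recolours nothing, and only declares its vertex to be a tail or a head. The totals are now $a_1+O(\Delta^{-0.1})$ and $a_2+O(\Delta^{-0.1})$.

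Two reserve arcs or loops \emph{conflict} if they share a vertex or claim clashing resources. Those containing a given vertex, or clashing with a given resource, have total weight $O(M)$. Indeed, by (K1) a given colour or sum is claimed as $m(x)$ or as $S(u)+i(u)$ by $O(M)$ vertices of a neighbourhood. Any other claim on it determines the arc once its owner is given. In particular, exceptional vertices make us discard weight only $O(RM)$ at the vertices of any one neighbourhood.

Choose each remaining arc or loop independently with probability $\eta$ times its weight. We claim that with positive probability no two chosen ones conflict and the following hold.

\begin{itemize}
\item[(R1)] Fix a side and a class $(t,j)$ at $u$. If $t$ is a state of possible tails on this side, then the sum of $2/\rho(x)$ over the chosen tails in this class and side is $\eta a_1n(u,t,j)+O(\eta^{1.1}\Delta)$. The same holds for heads, with $a_2$.
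\item[(R2)] If $v$ is dense and $e(v)\ge\Delta^{0.3}$, then at most $e(v)/4$ of its external neighbours are chosen tails or heads.
\end{itemize}

Here we count a vertex once for each chosen arc or loop at it. By Chernoff's inequality, an instance of (R1) fails with probability $\exp(-\Omega(\eta^{1.2}\Delta))$, and an instance of (R2) with probability $\exp(-\Omega(e(v)))$. An event concerning a vertex set $T$ shares variables with conflict events of total probability $O(\eta^2M|T|)=O(\eta^{1.5}|T|)$. So Theorem~\ref{LLL} applies, with $x_A=2\Prob(A)$ for conflicts and $x_A=\exp(-\Delta^{0.1})$ for the other events.

Recolour the chosen arcs and colour their core ends. The chosen tails and heads are the \emph{reserve vertices}. Delete all options (O1) whose arc meets a reserve vertex.

\subsection{Finishing Almost All Core Vertices}
We verify the hypotheses of Lemma~\ref{round}.

\emph{Slots.} Let $u$ be mobile and not a reserve vertex. For each state of the other end, $\alpha N$ residues of $\varphi(ux)$ give an option containing $\mathrm{out}(u)$. The same holds for $\mathrm{in}(u)$. By (K2) and (L1), these arcs have total $\omega$-weight $\alpha\lambda(u)+O(\Delta^{-0.4})$. By (R1), the deleted ones among them have weight
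$$\alpha\lambda(u)\,\eta\Big(\frac{a_1}{p^2}+\frac{a_2}{p+1}\Big)+O(\eta^{1.1})=\alpha\lambda(u)\frac{2\eta}{N^2}+O(\eta^{1.1}).$$
Both slots of $u$ therefore have load $\lambda(u)/(1+\eta^{1.05})+O(\eta^{1.1})$.

By (K2), the colours missing at a core vertex are equidistributed modulo $N$ up to $O(\Delta^{0.6})$. So the slot of an immobile core vertex has load $1/(1+\eta^{1.05})+O(\Delta^{-0.3})$. The slot of a unit has load between $1/3$ and $1$, and that of an edge has load $o(1)$. Thus all slots have load at most $1$, and those of non-reserve core vertices have load at least $1-2\eta^{1.05}$.

\emph{Other resources.} By Lemma~\ref{dec} and (L3), a resource $[U,c]$ of a unit has load at most $0.6$, so it satisfies (\ref{hyp}). Let $r$ belong to a core vertex $v$ with $n$ dense neighbours. By (L3),
$$\ell(r)\le\frac{\Delta+1-n}{\Delta}+0.9\tau+\frac n{2\Delta}\le1+\tau.$$
If $\ell(r)\le1-\eps^3/10$, then (\ref{hyp}) is immediate. Otherwise $n/(2\Delta)\le\eps^3/10+\tau$, so the core vertices of $N[v]$ contribute at least $1-\eps^3/5-\tau$ to $\ell(r)$. By (L3), those outside $B_v$ contribute at least $\eps^3/4$. For each such vertex $u$, those outside $N[u]$ also contribute at least $\eps^3/4$. Options contributed by two distinct non-adjacent vertices can clash only through their other members. By the codegree bound, such pairs have total weight $o(1)$. Hence $\pi(r)\ge\eps^6/32-o(1)$, and (\ref{hyp}) follows from the choice of $\tau$.

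\emph{The multisets.} For a core vertex $y$ and an integer $\sigma$, define a multiset $T_{y,\sigma}$ as follows. For each core vertex $z\in N[y]$ of $G'$, include the other end of the edge of $G'$ with old colour $S(z)+3-\sigma$ at $z$, if there is one. By (K1), the multiplicities are at most $M$. For each $T_{y,\sigma}$ and each closed neighbourhood, put into $\mathcal T$ the multiset of slots of its non-exceptional, non-reserve core vertices.

\emph{The first round.} We add two requirements to the first round of Lemma~\ref{round}.
\begin{itemize}
\item[(F1)] At most $\Delta/100$ units of any near-clique get a colour.
\item[(F2)] Let $v$ be a single in a tight near-clique $K$, with $e(v)\ge\Delta^{0.3}$. Then at least $\theta^2\eps\, e(v)/300$ of its external neighbours are small or get a colour that is also given to a unit of $K$.
\end{itemize}
Failure of (F1) is negligible, by Chernoff's inequality for the number of active options.

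For (F2) we may assume that fewer than $e(v)/4$ external neighbours are small. By (R2), the external neighbours then meet at least $e(v)/5$ distinct units or non-exceptional, non-reserve core vertices $z$. Each such $z$ has a slot of load at least $1/3$, all of whose options contain a resource $[z,c]$.

By Lemma~\ref{dec}, at least $\eps\Delta/4$ singles of $K$ are not adjacent to $z$. By (K3), for all but $O(R)$ unreserved colours $c$, at least $\eps\Delta/5$ of these singles have an option (O3) of colour $c$. These options clash with one another, but not with an option of colour $c$ at the slot of $z$. So (\ref{pair}) shows that $z$ gets a colour also given to such a single with probability at least $\theta^2\eps/40$.

Let $Y$ count the $z$ for which this happens. The term of $z$ is determined by the selected options clashing with its slot and with $[v,c]$, where $c$ is its colour. Every option of colour $c$ at any $z$ clashes with $[v,c]$. So facts (a) and (b) in the proof of Lemma~\ref{round} show that one variable changes $Y$ by $O(D^2)$, and that $V=O(D^4e(v))$, outside a negligible event. Since $\Ex Y\ge\theta^2\eps\,e(v)/200$, failure of (F2) is negligible.

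Now apply Lemma~\ref{round} with $\beta=2\eta^{1.05}$. Carry out all selected options (O1) and (O2), and those options (O3) that were selected in the first round. A \emph{defect} is a non-exceptional, non-reserve core vertex with an uncovered slot. Each closed neighbourhood and each $T_{y,\sigma}$ contains $O(\eta^{1.05}\Delta)$ defects, counted with multiplicity.

\subsection{Repairing the Defects}
An immobile defect has no colour and no recoloured edge, and we now declare it mobile. Every defect $v$ then lacks an outgoing edge, an incoming edge, or both. Each missing edge is a \emph{task}. We fulfil it by an edge $vz$ of $G'$, where $z$ is a chosen tail, and this edge becomes the incoming edge of $z$. Write $c=\varphi(vz)$.
\begin{itemize}
\item For an outgoing edge at $v$ we require that $i(z)\ne i(v)$, $c\equiv1\pmod{p+1}$ and $S(z)+3-c\in A$ modulo $p^2$. This choice claims $[v,c]$.
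\item For an incoming edge at $v$ we require that $i(z)=i(v)$, and that $S(v)+3-c$ and $S(z)+3-c$ both lie in $A$ modulo $p^2$. If $z$ is a core vertex, we also require $S(z)\ne S(v)$. This choice claims $\langle v,S(v)+3-c\rangle$.
\end{itemize}
In both cases the two ends agree on the new colour of $vz$, and this edge has not been recoloured before. If $z$ is a core vertex, it moves to the first row of the table, and the choice also claims $\langle z,S(z)+3-c\rangle$.

All chosen tails on one side have the same value of $S(z)$ modulo $p^2$, and $A-A=\mathbb Z_{p^2}$. So for each task some residue of $c$ modulo $N$ satisfies the congruences. By (K2) and (R1), the task has $\Omega(\eta\Delta)$ choices. By (K1), the condition $S(z)\ne S(v)$ and the exceptional vertices exclude only $O(RM)$ of them.

Join two choices for different tasks if they use the same $z$ or claim clashing resources. The choices using $z$ come from defects in $N(z)$. Those clashing with $[v,c]$ come from defects in $N[v]$. Those clashing with $\langle y,\sigma\rangle$ come from defects in $N[y]$ or in $T_{y,\sigma}$. Each occurrence of a defect accounts for at most two choices, so this graph has maximum degree $O(\eta^{1.05}\Delta)$. By Theorem~\ref{Hax}, all tasks can be fulfilled compatibly.

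The colours and sums claimed in the rounding are unreserved. Those claimed by reserve arcs have residue $0$ modulo $p+1$, respectively $0$ or $-1$ modulo $p^2$. Those claimed in the repair have residue $1$ modulo $p+1$, respectively a residue in $A$ modulo $p^2$. So the three stages do not interfere with each other. All core vertices and all edges outside near-cliques now have their final colours. The partial total colouring is proper, and adjacent core vertices have different weighted degrees.

\subsection{Colouring the Dense Vertices}
We colour the remaining units one near-clique $K$ at a time, with colours from $Q$. Let $K$ have $n$ vertices and $t$ pairs. First give the uncoloured pairs distinct colours not yet used in $K$. This can be done greedily, by (F1), since the external neighbours and edges of a pair forbid at most $8\eps\Delta$ colours.

Let $C$ be the set of colours of $Q$ still unused in $K$. It has at least $h:=\Delta+1-n+t$ more elements than there are uncoloured singles. Give each such single $v$ the list of colours in $C$ that appear neither on its edges nor on its external neighbours. This list has at least $0.9\Delta$ elements. It suffices to find distinct representatives of the lists.

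Suppose there are none. By Hall's theorem there are a set $U$ of at least $0.9\Delta$ singles and a set $B\subseteq C$ with $|B|>h$, such that no colour of $B$ is in the list of any $v\in U$. Let $g(v)\le e(v)$ be the number of colours of $B$ on the external neighbours of $v$. The other colours of $B$ lie on edges at $v$, so $\sum_{v\in U}(|B|-g(v))\le b_K|B|$ by (K3). Hence at least half of the vertices of $U$ satisfy
\begin{equation}\label{hall}
|B|-g(v)\le3b_K|B|/\Delta\le15\eps^2|B|.
\end{equation}

If $K$ is not tight, then $|B|>h\ge\eps\Delta/10$. These vertices then send more than $\eps\Delta^2/50$ edges out of $K$, contrary to Lemma~\ref{dec}(a).

So $K$ is tight, and its pairs form a maximum matching in the complement of $G[K]$. The non-neighbours in $K$ of a single are all paired. Two singles have at most two non-edges to any one pair, since otherwise the matching could be enlarged. So all singles but at most one have at most $t$ non-neighbours in $K$, and therefore satisfy
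$$e(v)\le\Delta-(n-1-t)=h<|B|.$$
It follows that $b_K\le6|B|+M$. Take $v\in U$ satisfying both (\ref{hall}) and $e(v)<|B|$.

If $|B|\le\Delta^{0.4}$, the middle term of (\ref{hall}) is less than $1$. Then $g(v)=|B|>e(v)$, which is impossible. If $|B|>\Delta^{0.4}$, then $e(v)\ge g(v)\ge\Delta^{0.3}$. Small vertices are still uncoloured, and colours used in $K$ are not in $B$. So (F2) gives $g(v)\le(1-\theta^2\eps/300)|B|$. This contradicts (\ref{hall}) when $\eps$ is small. Thus all dense vertices can be coloured.

\subsection{Adjusting the Weighted Degrees in Near-Cliques}\label{inside}
Again we treat one near-clique $K$ at a time, and put $n=|K|$. For $v\in K$, let $F(v)$ consist of the colour of $v$ and the colours of its external edges. Then $|F(v)|\le3\eps k$. Each colour lies in at most $8\eps k$ of these sets, by (K3), (L2), Lemma~\ref{shuffle}(I) and Lemma~\ref{dec}.

We shall choose a set $H(v)\subseteq[k]\setminus F(v)$ of $k-1-d(v)$ colours that will be absent at $v$. Note that $2\le k-1-d(v)\le3\eps k$. The remaining $d_K(v)$ colours, where $d_K$ is the degree in $G[K]$, are prescribed for the inner edges at $v$. Then $s(v)$ will equal $\sum[k]-\sum H(v)$. We need the following.
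\begin{itemize}
\item[(H1)] The numbers $\sum H(v)$ are distinct, and each avoids the at most $2\eps k$ values forbidden by the finished external neighbours of $v$.
\item[(H2)] Each colour is prescribed at an even number of vertices, and at no fewer than $n-3\sqrt\eps k$.
\end{itemize}
Given these, Theorem~\ref{Kee} colours the edges of $G[K]$ and finishes $K$.

First choose all but two elements of each $H(v)$ greedily, so that their sum $o(v)$ is divisible by $404$. We never use a colour that has already been chosen $\sqrt\eps k$ times. There are at most $4\sqrt\eps k$ such colours, so every residue class modulo $404$ remains available. Add the chosen colours to $F(v)$. Now $|F(v)|\le6\eps k$, and each colour lies in at most $2\sqrt\eps k$ of these sets.

Let $T$ be the set of colours lying outside an odd number of the sets $F(v)$. Its size is even, because $\sum_v(k-|F(v)|)=\sum_v(d_K(v)+2)$. It remains to give each $v$ a pair of colours outside $F(v)$. Regarded as edges, the pairs must have odd degree exactly at $T$. The \emph{totals}, meaning $o(v)$ plus the sum of the pair of $v$, must satisfy (H1).

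\emph{Most of the pairs.} Form a graph $\Gamma$ on the colours from the triangles $\{2j-1,2j,2j+1\}\subseteq[k]$, and delete the edges whose sum is divisible by $101$. The edges of $\Gamma$ have distinct sums, none of which is $2$ modulo $4$. Fewer than $0.02k$ triangles lose an edge, and none loses two. So $\Gamma$ is connected on $[k]$ or on $[k-1]$, and has maximum degree at most $4$.

Hence $\Gamma$ has a subgraph whose set of odd vertices is $T$, or differs from $T$ in just $k-1$ and $k$. Complementing the subgraph inside an intact triangle preserves this set. In this way each intact triangle can be made to contribute at most one edge, or at least two. The size of the subgraph thus ranges from at most $0.52k$ to at least $0.95k$, in steps of at most $3$. Choose it to have $f$ edges, with $0.94k\le f\le0.95k$.

List these edges as $e_1,\ldots,e_f$ by increasing sum, and the vertices as $v_1,\ldots,v_n$ by non-decreasing $o(v)$. For a shift $0\le j\le0.02k$, assign $e_i$ to $v_{i+j}$. The totals are then strictly increasing. For each vertex $v$, only $O(\eps k)$ edges meet $F(v)$ or give a forbidden total. By averaging, for some $j$ only $O(\eps k)$ assignments are of this kind, and we cancel them.

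Between $0.04k$ and $0.07k$ vertices now have no pair. The colours whose parity is still wrong form a set $T'$ of even size $O(\eps k)$. No total used so far is $2$ modulo $4$ or $0$ modulo $101$, whereas all further totals will be one or the other.

\emph{Correcting the parities.} Split $T'$ into pairs $a<a'$. For each pair take two vertices $v,v'$ that have no pair yet, with $a,a'\notin F(v)\cup F(v')$ and $o(v)\le o(v')$. Give them $\{a,z\}$ and $\{a',z\}$, where $a+z\equiv2\pmod4$ and $a'+z\equiv0\pmod{101}$. The two totals differ. There are about $k/404$ candidates for $z$. Only $O(\eps k)$ of them equal $a$ or $a'$, lie in $F(v)\cup F(v')$, or give a used or forbidden total.

\emph{The remaining vertices.} Let these be $w_1,\ldots,w_r$, where $0.03k\le r\le0.07k$. We give $w_i$ the pair $\{z_i,z_{i+1}\}$, with indices modulo $r$, where $z_1,\ldots,z_r$ are distinct colours congruent to $1$ modulo $4$. This changes no parity.

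Choose the $z_i$ in order. Each must avoid the earlier ones and $F(w_{i-1})\cup F(w_i)$. It completes at most two totals, which must be new and not forbidden. When choosing $z_{r-1}$ we also require $o(w_{r-1})+z_{r-1}\ne o(w_r)+z_1$, so that the last two totals differ. At most $0.21k+O(\eps k)$ of about $k/4$ candidates are excluded at any step, so the choice is always possible.

Every colour lies in $O(\eps k)$ of all the pairs. So (H1) and (H2) hold, and $K$ can be finished.

Finally, colour the small vertices one by one. For a small vertex $v$, the colours of its edges, the colours of its neighbours and the weighted degrees of its neighbours exclude at most $3d(v)\le\Delta$ colours. So a colour in $[k]$ is always available. This proves Theorem~\ref{main}.\qed

\section{Proof of the List Version}

We use three further results.
\begin{itemize}
\item Kahn~\cite{Kahn}: edge lists of size $(1+o(1))\Delta$ admit a proper edge colouring.
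\item Leader and Radcliffe~\cite{LR}: a sum of $d$ independent variables, each uniform on $n\ge2$ real numbers, takes any given value with probability $O(1/(n\sqrt d))$.
\item Loh and Sudakov~\cite{LS}: for each $\delta'>0$ there is $\gamma'>0$ such that parts of size $(1+\delta')D$ suffice in Theorem~\ref{Hax}, if no vertex has more than $\gamma'D$ neighbours in any one other part.
\end{itemize}
Reserving colours at random is a standard device, see~\cite{MRbook}. The analogue of Theorem~\ref{list} for sets is due to Kwa\'sny and Przyby{\l}o~\cite{KP}.

Trim all lists to size $\lceil(1+\delta)\Delta\rceil$, and put $q=\delta/20$. Call a vertex \emph{large} if its degree exceeds $\Delta/3$. Independently give each pair (vertex, colour) type $1$, $2$ or $3$, with probabilities $q$, $q$ and $1-2q$. Put each edge in a subgraph $H$ with probability $\Delta^{-0.9}$. Let $L_1(v)$ be the set of colours of type $1$ at $v$ in its list. By Chernoff's inequality and the Local Lemma we may assume that:
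\begin{itemize}
\item $\Delta(H)\le2\Delta^{0.1}$, and $d_H(v)\ge\Delta^{0.1}/4$ for large $v$;
\item $|L_1(v)|=(1+\delta+o(1))q\Delta$, and each colour of $L_1(v)$ lies in $L_1(u)$ for at most $(1+o(1))q\Delta$ neighbours $u$ of $v$;
\item each edge list has at least $q^2\Delta$ colours of type $2$ at both ends, and at least $(1+\delta/2)\Delta$ colours of type $3$ at both ends.
\end{itemize}

Colour the edges outside $H$ properly with colours of type $3$ at both ends, by Kahn's theorem. Give each edge of $H$ an independent uniformly random colour from a fixed set of $\lceil q^2\Delta\rceil$ colours of its list that have type $2$ at both ends. Let $t(v)$ be the sum of the edge colours at $v$. For adjacent large vertices $v,u$ put
$$Y_{vu}=\frac1\Delta\,\big|\{(a,b)\in L_1(v)\times L_1(u):t(v)+a=t(u)+b\}\big|\le1 .$$

Condition on the colours of the edges at $v$. By the bound of Leader and Radcliffe, $\Ex Y_{vu}=O(\Delta^{-0.05})$. Each remaining edge influences at most two of the $Y_{vu}$. So by Theorem~\ref{conc}(i), the event $\sum_uY_{vu}>\Delta^{0.96}$ has probability $\exp(-\Omega(\Delta^{0.96}))$.

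Two adjacent edges of $H$ get equal colours with probability $O(1/\Delta)$. Each such coincidence shares variables with $O(\Delta^{0.1})$ others, and the event at $v$ shares variables with $O(\Delta^{1.2})$ of them. Apply Theorem~\ref{LLL} with $x_A=2\Prob(A)$ for coincidences and $x_A=\exp(-\Delta^{0.5})$ for the other events. We obtain a proper edge colouring with $\sum_uY_{vu}\le\Delta^{0.96}$ for every large $v$.

Form a graph whose parts are the sets $L_1(v)$ for large $v$. For $uv\in E(G)$, join $a\in L_1(v)$ to $b\in L_1(u)$ if $a=b$ or $t(v)+a=t(u)+b$. Each part meets at most $\Delta^{1.96}$ edges of the second kind. From each part delete the at most $\Delta^{0.98}$ elements that lie on more than $\Delta^{0.98}$ such edges. The maximum degree is now at most $(1+o(1))q\Delta$, and the parts have size $(1+\delta+o(1))q\Delta$. No element has more than two neighbours in one part. The theorem of Loh and Sudakov gives colours for all large vertices. These differ from the colours of the incident edges, since their types differ.

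Each remaining vertex has at most $\Delta$ values to avoid, and is coloured greedily. This proves Theorem~\ref{list}.\qed

\section{Final remarks}

Theorem~\ref{main} implies that $\chi''(G)\le\Delta+3$ for large $\Delta$. Since different sums force different sets, it also gives the bound $\Delta+3$ conjectured by Zhang et al.~\cite{Zhang} for total colourings that distinguish neighbours by sets, in the same range.

Our threshold $\Delta_0$ is enormous, as it depends on the constants in Theorem~\ref{Kee}. Conjecture~\ref{conj} for smaller degrees is not settled here, and would need other methods. The proof of Theorem~\ref{main} also relies on Kempe changes and on residue classes, neither of which is available for arbitrary lists. It is natural to ask whether the error term in Theorem~\ref{list} can nevertheless be made constant.

\begin{conjecture}
There is a constant $C$ such that every graph has a neighbour sum distinguishing proper total colouring from any lists of $\Delta+C$ real numbers.
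\end{conjecture}

\end{document}
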